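\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qn}{\Q_n}
\newcommand{\Cp}{\mathbb C_p}
\renewcommand{\O}{\mathcal O}
\newcommand{\OC}{\O_{\Cp}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\BdR}{B^+_{\mathrm{dR}}}
\newcommand{\DdR}{D_{\mathrm{dR}}}
\newcommand{\Gp}{G_{\Qp}}
\newcommand{\Tb}{\overline T}
\newcommand{\Mb}{\overline M}
\newcommand{\Db}{\overline D}
\newcommand{\Eb}{\overline E}
\newcommand{\Hb}{\overline H}
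\newcommand{\Lb}{\overline\Lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\HH}{\mathbf H}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\mum}{\mu_{\min}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\rank}{rank}

\title[Selmer groups and Hodge--Tate periods]{Selmer groups of non-ordinary modular forms and Hodge--Tate periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the growth of the $p$-rank of the Bloch--Kato Selmer group of a newform along the cyclotomic $\Zp$-extension, in every weight, slope and level. When $\mu=0$, the rate of growth is an invariant of the Hodge--Tate period at $p$, which we compute for unramified coefficient fields. It follows that Kurihara's weight 2 formula persists in all weights when the residual representation is absolutely irreducible at $p$, and that the weight 2 equality between this $p$-rank and the $\lambda$-invariant of the Mazur--Tate element fails in every higher weight.
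\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and let $f$ be a newform of weight $k\geq 2$ and level $N$. Its coefficients lie in a finite extension $L$ of $\Qp$, with ring of integers $\O$, uniformizer $\varpi$ and residue field $\F$. Write $V_f$ for the Galois representation of $f$ with Hodge--Tate weights $0$ and $k-1$. Choose an integer $0\leq j\leq k-2$ and a stable lattice $T$ in $V=V_f(-j)$. We study the Bloch--Kato Selmer groups
$$
\Sel(\Qn)=H^1_f(\Qn,V/T)
$$
over the layers $\Qn$ of the cyclotomic $\Zp$-extension of $\Q$. These are the groups which correspond to the values $L(f,\chi,j+1)$. For $j=0$, their analytic counterparts are the Mazur--Tate elements $\theta_n(f)\in\O[G_n]$, where $G_n=\Gal(\Qn/\Q)$.

The non-ordinary case is well understood in weight 2, through the work of Kurihara \cite{Kurihara}, Perrin-Riou \cite{PR}, Kobayashi \cite{Kobayashi} and Sprung \cite{Sprung}. Put
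$$
q_n=\begin{cases}
p^{n-1}-p^{n-2}+\cdots+p-1 & \text{for $n$ even},\\
p^{n-1}-p^{n-2}+\cdots+p^2-p & \text{for $n$ odd},
\end{cases}
$$
so that $q_n=p^n/(p+1)+O(1)$. If $k=2$, $p\nmid N$ and the signed $\mu$-invariants vanish, then $\lambda(\theta_n(f))=q_n+\lambda^\pm$, with a sign given by the parity of $n$. The main conjecture then predicts
\begin{equation}
\label{eqn:PW}
\dim_\F\Sel(\Qn)[\varpi]=\lambda(\theta_n(f)).
\end{equation}
Pollack and Weston \cite[\S1]{PW} left open whether (\ref{eqn:PW}) holds in higher weight, and computed its right hand side for forms of medium weight or small slope. More recently, Gajek-Leonard and Lei \cite{GL} showed that $\lambda(\theta_n(f))=(k-1)q_n+O(1)$ for $k\leq p+1$, when the two signed $\mu$-invariants are finite and equal.

The algebraic results in higher weight are inequalities. Lei, Loeffler and Zerbes \cite{LLZ} give an upper bound for the order of the Tate--Shafarevich group when $3\leq k\leq p$ and $\ord_p(a_p)>\frac{k-1}{2p}$. Emerton, Pollack and Weston \cite{EPW}, and Kim \cite{Kim}, show under various hypotheses that a fixed multiple of the Mazur--Tate element lies in the Fitting ideal of the dual Selmer group. Here we compute the left hand side of (\ref{eqn:PW}).

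Some of our statements involve a hypothesis $(\mu)$, given in Definition \ref{defn:mu}. It is the form taken in this setting by the $\mu=0$ conjectures of Greenberg \cite{Greenberg} and Perrin-Riou \cite{PR}. We do not prove it in general. When $\Tb=T/\varpi T$ is absolutely irreducible at $p$, it depends only on $\Tb$, and so can be checked on any congruent form.

\subsection{Theorem for locally irreducible residual representations}

\begin{thmintro}
\label{thm:A}
Suppose that
\begin{enumerate}
\item $L/\Qp$ is unramified,
\item $\Tb|_{\Gp}$ is absolutely irreducible,
\item $(\mu)$ holds.
\end{enumerate}
Then there are integers $\lambda^+$ and $\lambda^-$ such that, for $n\gg0$,
$$
\dim_\F\Sel(\Qn)[p]=q_n+\begin{cases}\lambda^+&\text{for $n$ even},\\ \lambda^-&\text{for $n$ odd}.\end{cases}
$$
Moreover $\dim_\F\Sel(\Qn)[p^{i+1}]/\Sel(\Qn)[p^i]=q_{n-i}+O(1)$ for each fixed $i\geq0$.
\end{thmintro}

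The main term is thus the one found by Kurihara for supersingular elliptic curves. It does not depend on the weight, the slope, the twist $j$, or the power of $p$ in the level.

\subsection{Theorem for arbitrary forms}

Let $W\subset V\otimes_{\Qp}\Cp$ be the summand of positive weight in the Hodge--Tate decomposition. We call it the \emph{Hodge--Tate period}. By Scholze and Weinstein \cite[Theorem B]{SW}, the pair $(T,W)$ comes from a $p$-divisible group over $\OC$, even when $k>2$. In section \ref{sec:HT} we use the corresponding Breuil--Kisin--Fargues module to define a rational number $\alpha=\alpha(T)\in[0,\frac12]$. It does not depend on $j$.

If $V|_{\Gp}$ is irreducible, let $d$ be the largest number for which some primitive vector of $T$ lies in $W+p^d\,T\otimes\OC$. When $L=\Qp$, the period $W$ is a point of Drinfeld's upper half plane, and $d$ is the distance in the Bruhat--Tits tree from $T$ to the image of that point.

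\begin{thmintro}
\label{thm:B}
Let $f$, $L$, $j$ and $T$ be arbitrary. Set $r_n=1$ if $p\nmid N$ and $j=0$, and $r_n=p^{n/2}$ otherwise.
\begin{enumerate}
\item \label{B1} There is a periodic sequence of rational numbers $s_n\geq\alpha$ such that
$$
\dim_\F\Sel(\Qn)[\varpi]=s_np^n+O(r_n).
$$
We have $s_n=\alpha$ for all $n$ if and only if $(\mu)$ holds.
\item \label{B2} Suppose that $L/\Qp$ is unramified and that $V|_{\Gp}$ is irreducible. Write $d=m+\delta$ with $m\in\Z$ and $0\leq\delta<1$. Then
$$
\alpha=\frac{p-(p-1)\delta}{p^{m+1}(p+1)}.
$$
\item \label{B3} If $(\mu)$ holds in the situation of (\ref{B2}), then for each fixed $i\geq0$,
$$
\dim_\F\Sel(\Qn)[p^{i+1}]/\Sel(\Qn)[p^i]=\alpha p^{n-i}+O(r_n).
$$
\end{enumerate}
\end{thmintro}

Parts (\ref{B1}) and (\ref{B2}) are unconditional, and Theorem \ref{thm:global} gives the value of $s_n$ whether or not $(\mu)$ holds. Part (\ref{B2}) shows that $0<\alpha\leq 1/(p+1)$. So, in the situation of (\ref{B3}), the $p$-rank never grows faster than it does in weight 2.

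\subsection{Comparison with Mazur--Tate elements}

Let $\mum$ be the lower bound for the $\mu$-invariants of the $\theta_n(f)$ which is introduced in \cite{PW}.

\begin{thmintro}
\label{thm:C}
Let $f\in S_k(\Gamma_0(N))$ be non-ordinary at $p\nmid N$, with $k>2$. Suppose that $L/\Qp$ is unramified and that $(\mu)$ holds. Then for $n\gg0$:
\begin{enumerate}
\item if $\mu(\theta_n(f))=\mum$, and in particular if $\mu(\theta_n(f))=0$, then
$$
\lambda(\theta_n(f))-\dim_\F\Sel(\Qn)[p]\ \geq\ \frac{p^{n-1}}{p+1}-O(r_n);
$$
\item the Fitting ideal of $\Sel(\Qn)^\vee$ over $\O[G_n]$ is not contained in the ideal generated by the elements $p^{-\mum}\cores^n_m(\theta_m(f))$ with $m\leq n$.
\end{enumerate}
\end{thmintro}

Thus (\ref{eqn:PW}) is special to weight 2, whichever critical twist is used to define the Selmer group. So is Kurihara's conjecture \cite[Conjecture 0.3]{Kurihara} that Mazur--Tate elements generate the Fitting ideal. Section \ref{sec:example} gives examples in which $(\mu)$ is known, so that (\ref{eqn:PW}) fails unconditionally.

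\subsection{Sketch of the proofs}

The problem is mostly local. Let $H$ be the Iwasawa cohomology of $T$ at $p$, and let $E_n\subset H$ consist of the classes which satisfy the Bloch--Kato condition at level $n$. We need the position of $E_n$ modulo $\varpi$. The known families of explicit local classes do not give it, because in higher weight they need not span a saturated submodule.

We describe $E_n$ by equations. Through the reciprocity law of Cherbonnier and Colmez, a class in $E_n$ gives an element $x$ of the $(\vp,\Gamma)$-module of $T$ such that the image of $\vp^{-m}(x)$ in $V\otimes\Cp$ is very close to $W$, for all large $m\leq n$. Such conditions, imposed for all $m$, were used by Berger \cite{BergerNorms} to compute universal norms. We show that these approximate conditions force $\vp^{-n}(x)$ to lie, modulo $\varpi$ and up to a small error, in the Breuil--Kisin--Fargues module of $(T,W)$. This gives an inclusion between two lattices. They have nearly the same index, so they are nearly equal.

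\subsection{Outline}

Section \ref{sec:HT} defines and computes $\alpha$. Section \ref{sec:local} proves the local theorem, for de Rham representations of any dimension. Theorems \ref{thm:A} and \ref{thm:B} are deduced in section \ref{sec:global}, and Theorem \ref{thm:C} in section \ref{sec:MT}.

~\\
\noindent
{\bf Notation:}
The cyclotomic character $\chi$ has Hodge--Tate weight $1$. Write $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)$, let $\Delta$ be its torsion subgroup, and let $\gamma\in\Gamma$ satisfy $\chi(\gamma)=1+p$. Put $X=\gamma-1$, $\Lambda=\O[[X]]$, $\Lb=\F[[X]]$ and $\omega_n=(1+X)^{p^n}-1$. The completion of $\Qn$ at $p$ is $K_n$, and $\cK_m=\Qp(\mu_{p^m})$. Implied constants, and constants called $C$, are independent of $n$.

\section{An invariant of the Hodge--Tate period}
\label{sec:HT}

In this section and the next, $V$ is any de Rham representation of $\Gp$ of dimension $h$ over $L$, and $T$ is a stable lattice. Let $h_0$ be the number of Hodge--Tate weights which are $\leq0$, and let $W\subset V\otimes_{\Qp}\Cp$ be the sum of the Hodge--Tate components of weight $\geq1$. Put $W^+=W\cap(T\otimes\OC)$.

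\subsection{The ring $\Ainf$}

Let $R$ be the ring of integers of the tilt $\Cp^\flat$, and let $\Ainf$ be its ring of Witt vectors. Fix a compatible system $\ve\in R$ of primitive $p$-power roots of unity, and put
$$
\pi=[\ve]-1,\qquad \xi=\pi/\vp^{-1}(\pi),\qquad t=\log[\ve].
$$
We also write $\pi$ for $\ve-1\in R$. Normalize the valuation $v$ of $\Cp^\flat$ by $v(\pi)=1$. For $a\in\Q$, the symbol $\pi^a$ denotes an element of $\Cp^\flat$ of valuation $a$.

Let $\vt:\Ainf\to\OC$ be Fontaine's map, whose kernel is $(\xi)$, and put $\vt_i=\vt\circ\vp^i$. Then $\vt_i(\pi)=0$ for $i\geq0$, and $\vt_i(\xi)=p$ for $i\geq1$. The reduction of $\xi$ has valuation
$$
\nu=1-1/p .
$$
We give $\Cp$ the valuation with $v(p)=\nu$, which is compatible with $R/\xi=\OC/p$. The \emph{length} of a finitely presented torsion module over $R$ or $\OC$ is the sum of the valuations of its elementary divisors.

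\begin{lemma}
\label{lemma:ghost}
Let $u\in\Ainf$ have reduction $\bar u\in R$. If $\vt_i(u)\in p^s\OC$ for $0\leq i<s$, then $v(\bar u)\geq1-p^{-s}$. If $\vt_i(u)=0$ for all $i\geq0$, then $u\in\pi\Ainf$.
\end{lemma}

\begin{proof}
We use induction on $s$. For $s\geq1$, write $u=p^sa+\xi u_1$. For $1\leq i<s$ we have $p\,\vt_i(u_1)=\vt_i(u)-p^s\vt_i(a)$, so $\vp(u_1)$ satisfies the hypothesis for $s-1$. Hence
$$
v(\bar u)\geq\nu+p^{-1}(1-p^{1-s})=1-p^{-s}.
$$
If all $\vt_i(u)$ vanish, this gives $u=\pi a+pu'$. All $\vt_i(u')$ then vanish, and we iterate.
\end{proof}

\subsection{The module $M$}

Define
$$
M=M(T)=\{x\in T\otimes_{\Zp}\Ainf~:~\vt_i(x)\in W\text{ for all }i\geq0\}.
$$
This module is stable under $\O$ and $\Gp$. It contains $\pi T\otimes\Ainf$, and $(T\otimes\Ainf)/M$ has no $p$-torsion.

\begin{prop}
\label{prop:M}
The module $M$ is finite free over $\Ainf$, and $\vt_i(M)$ spans $W$ for every $i\geq0$.
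\end{prop}

\begin{proof}
We use Fargues' theorem \cite[Lemma 4.26 and Theorem 4.28]{BMS}. It concerns finite free $\Ainf$-modules $M_0$ with an isomorphism $(\vp^*M_0)[1/\vp(\xi)]\cong M_0[1/\vp(\xi)]$. It says that these are equivalent to pairs $(T,\Xi)$, with $T$ finite free over $\Zp$ and $\Xi$ a $\BdR$-lattice in $T\otimes B_{\mathrm{dR}}$. Under this equivalence, $M_0[1/\pi]=T\otimes\Ainf[1/\pi]$ compatibly with $\vp$, and $\Xi=M_0\otimes\BdR$.

Take $\Xi=\{x\in T\otimes\BdR:\vt(x)\in W\}$. By functoriality,
$$
\pi T\otimes\Ainf\subset M_0\subset T\otimes\Ainf ,
$$
and $\vt(M_0)$ spans $W$. The modules $M_0$ and $\vp(M_0)$ agree after inverting $\vp(\xi)$, and $\vt_i(\vp(\xi))=p$ for $i\geq0$. So $\vt_{i+1}(M_0)$ and $\vt_i(M_0)$ span the same space, and $M_0\subset M$.

Let $B$ be the matrix of a basis of $M_0$ in a $\Zp$-basis of $T$, and put $B'=\pi B^{-1}$. The entries of $B'$ lie in $\Ainf$. Since $B'B=\pi$,
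\begin{equation}
\label{eqn:kills}
\vt_i(B')\text{ kills }W\text{ for all }i\geq0.
\end{equation}
If $x\in M$, then $B'x$ is divisible by $\pi$, by Lemma \ref{lemma:ghost}. So $x=B(B'x/\pi)\in M_0$.
\end{proof}

We keep the matrices $B$ and $B'$ for later use. The reduction $\Mb=M/\varpi M$ embeds in
$$
\Tb\otimes_{\F_p}R=\prod_{\sigma:\F\to R}\Tb\otimes_{\F,\sigma}R ,
$$
and $\Gp$ permutes its components $\Mb_\sigma$ transitively.

\begin{defn}
Let $0\leq\alpha_1\leq\cdots\leq\alpha_h\leq1$ be the valuations of the elementary divisors of $\Mb_\sigma$ in $\Tb\otimes_\sigma R$. They are rational and independent of $\sigma$.
\end{defn}

Put $M'=\vp^{-1}(M)$. It is defined by the conditions $\vt_i(x)\in W$ for $i\geq1$, so $\vt$ induces an injection
\begin{equation}
\label{eqn:MM}
M'/M\hookrightarrow(T\otimes\OC)/W^+ .
\end{equation}
The image is finitely generated and contains all multiples of $\zeta_p-1=\vt(\vp^{-1}\pi)$. Hence $M'/M$ is free of rank $[L:\Qp]h_0$ over $\OC$.

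\begin{lemma}
\label{lemma:sum}
We have $\alpha_1+\cdots+\alpha_h=h_0$.
\end{lemma}

\begin{proof}
The module $\Mb'/\Mb=(M'/M)/\varpi$ has length $[\F:\F_p]h_0\nu$. Since $\vp^{-1}$ divides valuations by $p$, its length is also $[\F:\F_p]\,\nu\sum\alpha_i$.
\end{proof}

\subsection{The two-dimensional case}
\label{sec:two}

Suppose now that $h=2$ and $h_0=1$, and put $\alpha=\alpha(T)=\alpha_1$. Then
$$
\Mb_\sigma=\pi^\alpha Re_\sigma+\pi^{1-\alpha}\,\Tb\otimes_\sigma R
$$
for a primitive vector $e_\sigma$. If $\alpha<\frac12$, the reduction of $e_\sigma$ spans a well-defined line $\ell_\sigma\subset\Tb\otimes_\sigma\Fpbar$. The subspace $\ell=\bigoplus\ell_\sigma$ of $\Tb\otimes_{\F_p}\Fpbar$ is stable under the diagonal action of $\Gp$.

We will twice use the distance formula in the tree of a valued field. Let two lattices have elementary divisors of valuations $a\leq b$ and $a'\leq b'$ with respect to a third. Let $e$ and $e'$ be primitive vectors belonging to $a$ and $a'$. If one of the two lattices contains the other with cyclic quotient of length $l$, then
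\begin{equation}
\label{eqn:tree}
l=(b-a)+(b'-a')-2c,\qquad c=\min\{v(e\wedge e'),\,b-a,\,b'-a'\}.
\end{equation}

For $x\in T$, let $d(x)$ be the supremum of the $a$ with $x\in W^++p^a\,T\otimes\OC$. This function is $\Gp$-invariant. If $V$ is irreducible, then $W\cap V=0$. In that case $d(x)$ is finite and locally constant on primitive vectors, and we write $d=d(T)$ for its maximum on them.

\begin{prop}
\label{prop:alpha}
Suppose that $L/\Qp$ is unramified and that $V$ is irreducible. If $d=m+\delta$ with $m\in\Z$ and $0\leq\delta<1$, then
$$
\alpha=\frac{1-\nu\delta}{p^m(p+1)}.
$$
\end{prop}

\begin{proof}
Since $L$ is unramified, $\O\otimes\Ainf$ is a product of copies of $\Ainf$ indexed by $\sigma$. Each $M'_\sigma/M_\sigma$ is free of rank one over $\OC$, so $\Mb'_\sigma/\Mb_\sigma$ is cyclic of length $\nu$. Let $e'=\vp^{-1}(e)$, where $e=(e_\sigma)$. Then (\ref{eqn:tree}) gives, for every $\sigma$,
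\begin{equation}
\label{eqn:alphac}
(p+1)\alpha=1-pc,\qquad c=\min\{v(e_\sigma\wedge e'_\sigma),\,(1-2\alpha)/p\}.
\end{equation}
In particular $\alpha\leq1/(p+1)$, and so both $\nu-\alpha$ and $1-2\alpha$ exceed $\nu/2$.

Modulo $\xi$, the vector $\pi^\alpha e_\sigma$ lies in $W_\sigma^+/p$. So $e_\sigma$ generates the reduction of $W^+_\sigma$ modulo $\pi^{\nu-\alpha}$. In particular, $\ell$ is the reduction of $W^+$ modulo the maximal ideal.

\emph{The case $d=0$.} If $\ell$ were $\vp$-stable, it would descend to a line in $\Tb$, and we would have $d>0$. So $v(e_\sigma\wedge e'_\sigma)=0$ for some $\sigma$, and $\alpha=1/(p+1)$.

\emph{The case $0<d\leq\frac12$.} For any $d>0$, choose a basis $x,y$ of $T$ with $d(x)=d$. Two primitive vectors on which the function $d$ is positive are proportional modulo $p$. So the line $\F\bar x$ is $\Gp$-stable. We have $W^+_\sigma=\OC(x-\tau_\sigma y)$ with $\min_\sigma\ord_p\tau_\sigma=d$. If $d<1$, Galois conjugation shows that $\ord_p\tau_\sigma=d$ for all $\sigma$.

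If $d\leq\frac12$, we may therefore take $e_\sigma=\bar x-\tau'_\sigma\bar y$ with $v(\tau'_\sigma)=\nu d$. It follows that $c=\nu d/p$, and (\ref{eqn:alphac}) gives $\alpha=(1-\nu d)/(p+1)$.

\emph{Change of lattice.} Let $b(T)$ be the valuation of the image of the $\sigma$-component of (\ref{eqn:MM}). The image of $\vp^{-1}(\pi)T\otimes\Ainf$ in $M'_\sigma/M_\sigma$ has colength $1/p-b(T)$. This is less than $\nu$, so it may be computed modulo $p$. There it is the length of $\Mb'_\sigma/(\Mb_\sigma+\pi^{1/p}\,\Tb\otimes_\sigma R)$, which is $(\alpha+1/p)-1/p$. Thus
$$
\alpha(T)=1/p-b(T).
$$

Now let $x$ be any primitive vector for which $\F\bar x$ is stable, and put $T_x=\O x+pT$. Let $\beta_x$ be the valuation of the image of $\Mb_\sigma$ in $(\Tb/\F\bar x)\otimes_\sigma R$. Since $M'(T_x)=M'(T)\cap(T_x\otimes\Ainf)$, each component of $M'(T)/(M(T)+M'(T_x))$ is $\pi^{\beta_x/p}R/\pi^{\beta_x}R$, of length $\nu\beta_x$. The image of $T_x\otimes\OC$ has valuation $\nu\min\{d(x),1\}$ in each component of $(T\otimes\OC)/W^+$. Comparing $b(T_x)$ with $b(T)$, we find
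\begin{equation}
\label{eqn:isog}
\alpha(T_x)=\alpha(T)+\nu\bigl(\min\{d(x),1\}-\beta_x\bigr).
\end{equation}
We need two instances of this formula.
\begin{enumerate}
\item[(a)] If $d(x)=0$, then $\beta_x=\alpha(T)$, so $\alpha(T_x)=\alpha(T)/p$.
\item[(b)] If $0<d(x)=d\leq\frac12$, then $\beta_x=\alpha(T)+\nu d$ and $\nu d=1-(p+1)\alpha(T)$. So $\alpha(T_x)=1/p-\alpha(T)$.
\end{enumerate}

\emph{The case $d>\frac12$.} Take a basis $x,y$ with $d(x)=d$, and put $T'=T_x$. Then $T'_{py}=pT$, which has the same invariants as $T$. If $d<1$, then $d(T')=1-d$, and this maximum is attained at $py$. By (b),
$$
\alpha(T)=\frac1p-\frac{1-\nu(1-d)}{p+1}=\frac{1-\nu d}{p+1}.
$$
If $d\geq1$, then $d(T')=d-1$, and the function $d$ of $T'$ vanishes at $py$. By (a), $\alpha(T)=\alpha(T')/p$, and we conclude by induction on $m$.
\end{proof}

This proves part (\ref{B2}) of Theorem \ref{thm:B}.

\section{The Bloch--Kato condition modulo $\varpi$}
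\label{sec:local}

\subsection{Statement of theorem}

We return to arbitrary $h$. Put
$$
H=\varprojlim H^1(K_n,T),\qquad \Hb=\varprojlim H^1(K_n,\Tb),\qquad H^2_\Iw=\varprojlim H^2(K_n,T).
$$
The modules $H$ and $\Hb$ are finitely generated of rank $h$ over $\Lambda$ and $\Lb$, and $H^2_\Iw$ is finitely generated over $\O$. The map $H/\varpi H\to\Hb$ is injective with finite cokernel, and there are exact sequences
\begin{equation}
\label{eqn:localdescent}
0\to H/\omega_nH\to H^1(K_n,T)\to H^2_\Iw[\omega_n]\to0.
\end{equation}

Let $E_n\subset H$ be the preimage of $H^1_f(K_n,V)$. Then $\omega_nH\subset E_n\subset E_{n-1}$. By \cite[Corollary 3.8.4]{BK}, the codimension of $H^1_f(K_n,V)$ is $h_0p^n+\dim H^2(K_n,V)$. Hence
\begin{equation}
\label{eqn:rank}
H/E_n\text{ is free over $\O$ of rank }h_0p^n+O(1).
\end{equation}

Let $D(T)\subset T\otimes W(\Cp^\flat)$ be the $(\vp,\Gamma)$-module of $T$; here $W(\Cp^\flat)$ denotes the Witt vectors. Let $\Db=D(\Tb)$. It is a vector space of dimension $h$ over $\F((\pi))$, and
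$$
\Db\otimes_{\F_p((\pi))}\Cp^\flat=\Tb\otimes_{\F_p}\Cp^\flat .
$$
Fontaine's isomorphism \cite[Th\'eor\`eme II.1.3]{CC} identifies $H$ with $(D(T)^{\psi=1})^\Delta$, and $\Hb$ with $(\Db^{\psi=1})^\Delta$. Every element $y$ of $D(T)$ or $\Db$ is uniquely a sum
$$
y=\sum_{a=0}^{p-1}(1+\pi)^a\vp(y_a),\qquad y_a=\psi\bigl((1+\pi)^{-a}y\bigr).
$$
We have $(\gamma y)_a=(1+\pi)^a\gamma(y_a)$. From now on, we let $X$ act on $\Db$ by $(1+\pi)\gamma-1$. The map
$$
\kappa:\Hb\to\Db,\qquad y\mapsto y_1
$$
then commutes with $X$.

Fix a $\Gamma$-stable $\F[[\pi]]$-lattice $\cN\subset\Db$. The \emph{colength} of an open compact $\F$-subspace of $\Db$ is its dimension relative to $\cN$, counted positively for subspaces of $\cN$. Let $\Eb_n\subset\Db$ be the image of $E_n$ under $\kappa$, and put
$$
N_n=\Db\cap\vp^n(\Mb).
$$
We will see that $\Db$ has dimension $h$ over $\F((X))$, and that $\cN$, $\Eb_n$ and $N_n$ are $\Lb$-lattices in it. In this section, $r_n=1$ if $V$ is crystalline with all weights $\geq0$, and $r_n=p^{n/2}$ otherwise.

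\begin{thm}
\label{thm:local}
\noindent
\begin{enumerate}
\item The intersection $\Eb_n\cap N_n$ has codimension $O(r_n)$ in both $\Eb_n$ and $N_n$.
\item The $R$-span of $N_n$ has colength $O(r_n)$ in $\vp^n(\Mb)$.
\item The elementary divisors of the $\Lb$-lattice $\Eb_n$, with respect to any fixed lattice, have $X$-adic valuations $\alpha_ip^n+O(r_n)$ for $1\leq i\leq h$.
\end{enumerate}
\end{thm}

\subsection{A filtration lemma}

The next lemma is a version modulo $\varpi$ of the estimates for the action of $\Gamma$ on the kernel of $\psi$ in \cite{CCover}. See also the comparison of Iwasawa invariants under the Mellin transform in \cite[\S2.3]{LLZ}.

\begin{lemma}
\label{lemma:filt}
\noindent
\begin{enumerate}
\item The operator $X$ is bijective on $\Db$, and $\pi^{i+C}\cN\subset X^i\cN\subset\pi^{i-C}\cN$ for all $i\in\Z$.
\item A $\Gamma$-stable $\F((\pi))$-subspace of $\Db$ is an $\F((X))$-subspace of the same dimension. A $\Gamma$-stable $\F[[\pi]]$-lattice is a $\Lb$-lattice.
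\item The map $\kappa$ has finite kernel, and its image is a $\Lb$-lattice.
\end{enumerate}
\end{lemma}

\begin{proof}
In a basis of $\cN$, let $P$ and $U_s$ be the matrices of $\vp$ and of $\gamma_s=\gamma^{p^s}$. From $U_s\gamma_s(P)=P\vp(U_s)$ we get
$$
U_s-1=P\,\vp(U_s-1)\,\gamma_s(P)^{-1}+\bigl(P\gamma_s(P)^{-1}-1\bigr).
$$
The first term on the right has valuation at least $p\,v(U_s-1)-C$. The second has valuation at least $p^{s+1}-C$, because $v(\gamma_s\pi-\pi)=p^{s+1}$. By continuity $v(U_s-1)\to\infty$, so $v(U_s-1)\geq p^{s+1}-C$ for large $s$. We may therefore fix $s$ such that $\gamma_s-1$ maps $\pi^i\cN$ into $\pi^{i+p^s+1}\cN$ for all $i$.

Now $X^{p^s}=(1+\pi)^b\gamma_s-1$, where $b=((1+p)^{p^s}-1)/p$ is exactly divisible by $p^s$. So $X^{p^s}$ is the product of the scalar $(1+\pi)^b-1$, of valuation $p^s$, and an operator which is the identity on each $\pi^i\cN/\pi^{i+1}\cN$. It therefore maps $\pi^i\cN$ bijectively onto $\pi^{i+p^s}\cN$, and does the same inside any $\Gamma$-stable subspace. Since $X$ preserves each $\pi^i\cN$, parts (1) and (2) follow.

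The group $\Delta$ permutes the summands $(1+\pi)^a\vp(\Db)$ with $a\neq0$ transitively. So $\kappa(y)=0$ implies $y=\vp(\psi y)=\vp(y)$, that is, $y\in\Tb$. Thus the kernel of $\kappa$ is finite, and its image is finitely generated of rank $h$.
\end{proof}

\subsection{A key estimate}

For an integer $c\geq1$, let
$$
\cB_c=\Bigl\{\sum_{l\geq0}p^l[x_l]\in W(\Cp^\flat)~:~v(x_l)\geq-c(l+1)\text{ for all }l\Bigr\}.
$$
This is a weakly closed, Galois-stable $\Ainf$-module. An element of $D(T)$ is overconvergent if it lies in some $T\otimes\cB_c$. The operator $\psi$ preserves overconvergence. We use three results of Cherbonnier and Colmez.
\begin{enumerate}
\item[(i)] Elements of $D(T)^{\psi=1}$ are overconvergent \cite[Proposition III.3.2]{CC}.
\item[(ii)] For $m$ large in terms of $c$, the map $\vp^{-m}$ sends $D(T)\cap(T\otimes\cB_c)$ into the intersection of $V\otimes\BdR$ with $\cK_m((t))\otimes\DdR(V)$ \cite[Proposition III.2.1]{CC}.
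\item[(iii)] For $m$ large and $y\in D(T)^{\psi=1}$, the coefficient of $t^0$ in $p^{-m}\vp^{-m}(y)$ is the dual exponential of the class of $y$ in $H^1(\cK_m,V)$ \cite[Th\'eor\`eme IV.2.1]{CC}.
\end{enumerate}
As $H$ is finitely generated, we can fix $c$ such that $y$ and all the $y_a$ lie in $T\otimes\cB_c$ for every $y\in H$. Fix $m_0\geq1$ such that (ii) and (iii) hold for $m\geq m_0$, and such that $c/p^{m_0}\leq\nu/2$.

\begin{prop}
\label{prop:key}
There is a constant $C$ such that, for all $y\in E_n$ and $m_0\leq m\leq n$,
$$
\vt(\vp^{-m}y_1)\in W+p^{m-C}\,T\otimes\OC .
$$
If all Hodge--Tate weights of $V$ are $\geq0$, then $\vt(\vp^{-m}y_1)\in W$.
\end{prop}

\begin{proof}
Choose a $\Qp$-basis $(\eta_i)$ of $\DdR(V)$ adapted to the filtration. If $w_i$ are the corresponding weights, the $t^{w_i}\eta_i$ form a basis of $V\otimes\BdR$. The space $W$ is spanned by the $\vt(t^{w_i}\eta_i)$ with $w_i\geq1$. Fix $i$ with $w_i=-w\leq0$, and let
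$$
g:V\otimes\BdR\to\BdR/t^{w+1}
$$
be the $i$-th coordinate. We must show that $\vt(g(\vp^{-m}y_1))\in p^{m-C}\OC$, and that it vanishes if $w=0$.

We first bound $g(\vp^{-m-1}y)$. Take $p^\flat\in R$ with $\vt([p^\flat])=p$. Then $[p^\flat]\equiv p\pmod\xi$, so the binomial expansion gives $[p^\flat]^{-s}\in p^{-s-w}\Ainf/\xi^{w+1}$ for $s\geq0$. By the choice of $m_0$, the $l$-th term of an element of $\vp^{-m-1}(\cB_c)$ lies in $p^l[p^\flat]^{-\lceil(l+1)/2\rceil}\Ainf$. Together with (ii), this shows that
$$
g(\vp^{-m-1}y)\in\bigl(p^{-C}\Ainf/\xi^{w+1}\bigr)\cap\bigl(\cK_{m+1}[t]/t^{w+1}\bigr),
$$
with $C$ independent of $m$ and $y$.

Put $u=\vp^{-m-1}[\ve]=\zeta\exp(t/p^{m+1})$, where $\zeta$ is a root of unity of order $p^{m+1}$. The minimal polynomial $\Phi$ of $\zeta$ satisfies $\Phi(u)=\xi$. So $Z\mapsto u$ defines a map
$$
\Zp[Z]/\Phi(Z)^{w+1}\to\Ainf/\xi^{w+1}.
$$
On each graded piece it is the inclusion $\Zp[\zeta]\subset\OC$. It is therefore injective with torsion-free cokernel. After inverting $p$, its image is $\cK_{m+1}[t]/t^{w+1}$, by a dimension count. Hence
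$$
g(\vp^{-m-1}y)=\sum_aP_au^a\qquad\text{with }P_a\in p^{-C}\Zp .
$$

Since $m\leq n$, the class of $y$ over $\cK_{m+1}$ lies in $H^1_f$, and its dual exponential is zero. By (iii), the coefficient of $t^w$ in $g(\vp^{-m-1}y)$ vanishes. This says that
$$
\sum_aa^wP_a\zeta^a=0 .
$$
The $\zeta^b$ with $0\leq b<p^m$ form a basis of $\cK_{m+1}$ over $\cK_1$. So the sum vanishes when $a$ is restricted to any one class $b$ modulo $p^m$. On such a class, $a^w\equiv b^w\pmod{p^m}$. For $p\nmid b$, we conclude that
$$
\sum_{a\equiv b\ (p^m)}P_a\zeta^a\in p^{m-C}\OC ,
$$
and that this sum is zero if $w=0$.

Add these sums over all $b\equiv1\pmod p$. The result is the component of $\sum P_a\zeta^a$ in $\zeta\cK_m$, for the decomposition $\cK_{m+1}=\bigoplus_{a=0}^{p-1}\zeta^a\cK_m$. On the other hand,
$$
\sum_aP_a\zeta^a=\vt\bigl(g(\vp^{-m-1}y)\bigr)=\sum_{a=0}^{p-1}\zeta^a\,\vt\bigl(g(\vp^{-m}y_a)\bigr),
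$$
and $\vt(g(\vp^{-m}y_a))\in\cK_m$ by (ii). So that component is $\zeta\,\vt(g(\vp^{-m}y_1))$.
\end{proof}

\begin{cor}
\label{cor:incl}
There are integers $0\leq r_n'=O(r_n)$ such that $\pi^{r'_n}\Eb_n\subset N_n$.
\end{cor}

\begin{proof}
We may assume that $n$ is large. Let $y\in E_n$. In a $\Zp$-basis of $T$, write $y_1=\sum p^l[x_l]$ coordinatewise, and put
$$
x=[\ve-1]^{2cn}\sum_{l<2n}p^l[x_l]\ \in\ T\otimes\Ainf .
$$
For $m\geq m_0$ and $l\geq2n$, the image of $p^l[x_l]$ under $\vt\circ\vp^{-m}$ is divisible by $p^{n-1}$. So, after enlarging $C$, Proposition \ref{prop:key} holds with $x$ in place of $y_1$.

Let $u=B'\vp^{-n}(x)$. By (\ref{eqn:kills}), $\vt_i(u)$ is divisible by $p^{n-i-C}$ for $0\leq i\leq n-m_0$. Lemma \ref{lemma:ghost}, with $s=\lfloor(n-C)/2\rfloor$, gives $v(\bar u)\geq1-p^{-s}$. Since $\pi\vp^{-n}(x)=Bu$, we obtain
$$
\pi^{p^{-s}}\vp^{-n}(\bar x)\in\Mb .
$$
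Now apply $\vp^n$, and take $r'_n=2cn+p^{n-s}$.

Suppose that $V$ is crystalline with weights $\geq0$, and let $\mathbf N(T)$ be the Wach module. By \cite[Theorem A.3]{Berger}, $D(T)^{\psi=1}$ lies in $\pi^{-1}\mathbf N(T)$. This $\Zp[[\pi]]$-module is $\psi$-stable, and lies in $\pi^{-c'}T\otimes\Ainf$ for some $c'$. We may then take $x=\pi^{c'}y_1$. Now $\vt_i(u)=0$ for $0\leq i\leq n-m_0$, so we may take $s=n-m_0$ and $r'_n=c'+p^{m_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

The $\F[[\pi]]$-lattices $N_n$ and $\pi^{-r'_n}N_n$ are $\Gamma$-stable, so they are $\Lb$-lattices. By (\ref{eqn:rank}) and Lemma \ref{lemma:filt}, $\Eb_n$ is a $\Lb$-lattice of colength $h_0p^n+O(1)$. Consider the two inclusions
$$
\Eb_n\subset\pi^{-r'_n}N_n,\qquad RN_n\subset\vp^n(\Mb).
$$
The first shows that $N_n$ has colength at most $h_0p^n+O(r_n)$. The lattices $R\cN$ and $\Tb\otimes R$ are commensurable, so the second inclusion and Lemma \ref{lemma:sum} show that it has colength at least $h_0p^n-O(1)$. Both inclusions therefore have colength $O(r_n)$. This proves (1) and (2).

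By (2), the elementary divisors of $N_n$ over $\F[[\pi]]$ have valuations $\alpha_ip^n+O(r_n)$. Let $a_1\leq\dots\leq a_h$ be the valuations of those of $\Eb_n$ over $\Lb$. By (1) and Lemma \ref{lemma:filt}, the colengths of $\Eb_n+X^l\cN$ and $N_n+\pi^l\cN$ differ by $O(r_n)$, uniformly in $l$. That is,
$$
\sum_i\min\{l,a_i\}=\sum_i\min\{l,\alpha_ip^n\}+O(r_n).
$$
Subtract $(h-s)l$ from both sides and maximize over $l$. This gives $\sum_{i\leq s}a_i=\sum_{i\leq s}\alpha_ip^n+O(r_n)$ for every $s$, and (3) follows. \qed

\subsection{Limit lines}
\label{sec:lines}

Assume again that $h=2$ and $h_0=1$. With respect to a fixed $\Lb$-lattice $\cN_0$, write
$$
\Eb_n=X^{a_n}\Lb e_n+X^{b_n}\cN_0,\qquad a_n\leq b_n,
$$
with $e_n\in\cN_0$ primitive. Then $a_n=\alpha p^n+O(r_n)$ and $a_n+b_n=p^n+O(1)$.

Suppose that $\alpha<\frac12$, and recall the subspace $\ell$ of section \ref{sec:two}. Put
$$
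\cL_n=\Db\cap\bigl(\vp^n(\ell)\otimes_{\Fpbar}\Cp^\flat\bigr).
$$
By Hilbert's Theorem 90, $\cL_n$ is a $\Gamma$-stable $\F((\pi))$-line, and hence an $\F((X))$-line. It is periodic in $n$, since $\ell$ is defined over a finite field. Let $\beta$ be the valuation of the image of $\Mb_\sigma$ in $(\Tb\otimes_\sigma R)/(\ell_\sigma\otimes R)$. By the definition of $\ell$, we have $\alpha<\beta\leq1-\alpha$. If $\alpha=\frac12$, we put $\cL_n=0$.

For a finitely generated $\Lb$-submodule $U\subset\Db$, define
$$
c_n(U)=\begin{cases}
1&\text{if }U=0,\\
\beta&\text{if $U$ has rank one and }U\subset\cL_n,\\
\alpha&\text{if $U$ has rank one and }U\not\subset\cL_n,\\
0&\text{if $U$ has rank two.}
\end{cases}
$$

\begin{cor}
\label{cor:lines}
The colength of $\Eb_n+U$ is $c_n(U)p^n+O(r_n)$. If $\alpha<\frac12$, the valuation of the image of $e_n$ in $\Db/\cL_n$ tends to infinity.
\end{cor}

\begin{proof}
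The cases where $U$ has rank zero or two are clear. If $\alpha=\frac12$, then $a_n$ and $b_n$ are both $p^n/2+O(r_n)$, which settles that case too.

Let $\alpha<\frac12$. By parts (1) and (2) of Theorem \ref{thm:local}, the image of $\Eb_n$ in $\Db/\cL_n$ has colength $\beta p^n+O(r_n)$. This settles the case $0\neq U\subset\cL_n$. It also shows that the image of $e_n$ has valuation at least $(\beta-\alpha)p^n-O(r_n)$. Finally, let $U=\Lb z$. For large $n$ with $z\notin\cL_n$, the number $\ord_X(e_n\wedge z)$ is therefore bounded. The colength of $\Eb_n+U$ relative to $\cN_0$ is then
\begin{equation}
\label{eqn:transversal}
a_n+\ord_X(e_n\wedge z),
\end{equation}
as required.
\end{proof}

The next two statements sharpen this for unramified coefficients.

\begin{lemma}
\label{lemma:cyclic}
Suppose that $L/\Qp$ is unramified and that $V$ is irreducible. Then $(H/E_n)\otimes\Q\cong L[G_n]$, and $E_{n-1}/E_n$ is free of rank one over the discrete valuation ring $\O[\zeta_{p^n}]=\Lambda/(\omega_n/\omega_{n-1})$.
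\end{lemma}

\begin{proof}
Neither $V$ nor $V^*(1)$ has invariants over $\bigcup K_n$, since both are irreducible with distinct Hodge--Tate weights. So $H^2_\Iw$ is finite, and by local duality $(H/E_n)\otimes\Q$ is dual to $H^1_f(K_n,V^*(1))$. By the exact sequence of \cite[Corollary 3.8.4]{BK}, this representation of $G_n$ is isomorphic to $K_n\otimes\DdR(V^*(1))/\mathrm{Fil}^0$, which is the regular representation. Hence $E_{n-1}/E_n$ is a lattice in $L(\zeta_{p^n})$.
\end{proof}

\begin{prop}
\label{prop:exact}
Suppose that $\Tb$ is absolutely irreducible.
\begin{enumerate}
\item If $\alpha<\frac12$, then $\cL_n$ alternates between two distinct lines. The unordered pair of lines depends only on $\Tb$.
\item If $L/\Qp$ is unramified, then $\alpha=1/(p+1)$. Taking $\cN_0=\kappa(\Hb)$, the difference $a_n-q_n$ depends only on the parity of $n$ for $n\gg0$.
\end{enumerate}
\end{prop}

\begin{proof}
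Inertia acts on $\Tb\otimes_\sigma\Fpbar$ through two distinct characters. A $\Gp$-stable family of lines is determined by one of its components, and that component is an eigenline of inertia. So there are at most two such families. The families $\ell$ and $\vp(\ell)$ are distinct, since otherwise $\ell$ would descend to a stable line in $\Tb$. This proves (1).

In (2) we have $d=0$, because $d>0$ would give a stable line in $\Tb$. So $\alpha=1/(p+1)$. The module $H$ is free, $\Hb=H/pH$, and $\kappa$ is injective. By Lemma \ref{lemma:cyclic}, $a_n+b_n=p^n$, and $\Eb_{n-1}/\Eb_n$ is cyclic of length $p^n-p^{n-1}$.

By (1) and Corollary \ref{cor:lines}, the lines spanned by $e_n$ converge to two distinct limits along even and odd $n$. So $\ord_X(e_n\wedge e_{n-1})$ is equal to a constant $c$ for $n\gg0$. Formula (\ref{eqn:tree}) now reads
$$
a_n+a_{n-1}=p^{n-1}-c .
$$
Since $q_n+q_{n-1}=p^{n-1}-1$, we get $a_n-q_n=a_{n-2}-q_{n-2}$.
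\end{proof}

\section{Selmer groups}
\label{sec:global}

\subsection{Statement of theorem}

We return to $V=V_f(-j)$. At $p$ it is de Rham with weights $k-1-j\geq1$ and $-j\leq0$, and it is crystalline if $p\nmid N$. So section \ref{sec:lines} applies, with $r_n$ as in Theorem \ref{thm:B}.

Let $S$ be the set of places dividing $Np\infty$, and let $G_{S,n}$ be the Galois group of the maximal extension of $\Qn$ unramified outside $S$. Put $\HH^i=\varprojlim H^i(G_{S,n},\Tb)$. These are finitely generated $\Lb$-modules. Shapiro's lemma gives exact sequences
\begin{equation}
\label{eqn:globaldescent}
0\to\HH^1/X^{p^n}\to H^1(G_{S,n},\Tb)\to\HH^2[X^{p^n}]\to0 .
\end{equation}
Let $\mu_0=\rank\HH^2$. As $V$ is odd, the global Euler characteristic formula gives $\rank\HH^1=\mu_0+1$. Let $U\subset\Db$ be the image of $\HH^1$ under localization at $p$ followed by $\kappa$.

\begin{thm}
\label{thm:global}
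We have
$$
\dim_\F\Sel(\Qn)[\varpi]=\bigl(\mu_0+c_n(U)\bigr)p^n+O(r_n).
$$
\end{thm}

\begin{defn}
\label{defn:mu}
We say that $(\mu)$ holds if $\mu_0=0$ and $U$ is contained in none of the $\cL_n$.
\end{defn}

If $\mu_0\geq1$, then $\mu_0+c_n(U)>\alpha$. If $\mu_0=0$, then $U$ has rank at most one, so $c_n(U)\geq\alpha$, with equality exactly when $U\not\subset\cL_n$. Thus Theorem \ref{thm:global} implies part (\ref{B1}) of Theorem \ref{thm:B}.

\begin{remark}
\label{rmk:mu}
\noindent
\begin{enumerate}
\item The condition $\mu_0=0$ is Conjecture A of Coates and Sujatha \cite{CS} for $\Tb$.
\item Suppose that $\Tb|_{\Gp}$ is reducible and that inertia does not act by scalars. Then, for $\alpha<\frac12$, we have $\ell=\Tb^+\otimes\Fpbar$ for a stable line $\Tb^+$, and $\cL_n=D(\Tb^+)$. Hypothesis $(\mu)$ says that the map from $\HH^1$ to the local Iwasawa cohomology of $\Tb/\Tb^+$ has finite kernel. This is Greenberg's condition $\mu=0$ for the pair $(\Tb,\Tb^+)$.
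\item \label{rmk:irr} Suppose that $\Tb|_{\Gp}$ is absolutely irreducible. By Proposition \ref{prop:exact}, $(\mu)$ is the same condition for all lattices with reduction $\Tb$ and $\alpha<\frac12$, and in particular for all those with unramified coefficients. It implies $(\mu)$ for those with $\alpha=\frac12$. For a supersingular elliptic curve, it holds if and only if $\Sel(\Qn)[p]$ has dimension $q_n+O(1)$, as predicted by (\ref{eqn:PW}) when $\mu^\pm=0$.
\end{enumerate}
\end{remark}

\subsection{Proof of Theorem \ref{thm:global}}

Consider the classes in $H^1(G_{S,n},\Tb)$ which lie, at each prime above $S$, in the image of the local group $H^1_f$ of $T$. They surject onto $\Sel(\Qn)[\varpi]$ with kernel of dimension at most $2$.

The number of primes of $\Qn$ above $N$ is bounded, and at those not above $p$ the local cohomology of $\Tb$ has bounded dimension. We may therefore drop the conditions there at a cost of $O(1)$. At $p$, the natural map
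$$
H/(E_n+\varpi H)\to H^1(K_n,\Tb)/\mathrm{im}\,H^1_f(K_n,T)
$$
has kernel and cokernel of bounded dimension. This follows from (\ref{eqn:localdescent}), because $H^2_\Iw$ is finitely generated over $\O$.

Choose a free submodule $\HH_0\subset\HH^1$ of finite index whose localization lies in $H/\varpi H$. The last term of (\ref{eqn:globaldescent}) is bounded, so
$$
\dim\Sel(\Qn)[\varpi]=\dim\ker\Bigl(\HH_0/X^{p^n}\to H/(E_n+\varpi H)\Bigr)+O(1).
$$
The source has dimension $(\mu_0+1)p^n$, and the target has dimension $p^n+O(1)$. By Corollary \ref{cor:lines}, the cokernel has dimension $c_n(U)p^n+O(r_n)$. The theorem follows. \qed

\subsection{The group structure}

Part (\ref{B3}) of Theorem \ref{thm:B} follows from the next proposition. Together with Proposition \ref{prop:exact}, it also gives the last assertion of Theorem \ref{thm:A}.

\begin{prop}
\label{prop:structure}
Suppose that $L/\Qp$ is unramified, that $V|_{\Gp}$ is irreducible, and that $(\mu)$ holds. Then for each fixed $i\geq0$,
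$$
\dim_\F\Sel(\Qn)[p^{i+1}]/\Sel(\Qn)[p^i]=a_{n-i}+O(1).
$$
\end{prop}

\begin{proof}
Since $\HH^2$ is finite, $\varprojlim H^2(G_{S,n},T)$ is finitely generated over $\O$. So there is a class $z\in\varprojlim H^1(G_{S,n},T)$ whose reduction generates a submodule of finite index in $\HH^1$. The map $\Lambda/(p^i,\omega_n)\to H^1(G_{S,n},T/p^i)$ defined by $z$ has kernel and cokernel of bounded length. For $i=1$ this follows from (\ref{eqn:globaldescent}). The general case follows by induction, since the groups $H^0$ and $H^2$ are bounded.

Write $z$ also for the localization in $H$, and put $Y_n=H/(E_n+\Lambda z)$. As in the previous proof, $\Sel(\Qn)[p^i]$ has the same length, up to $O(1)$, as the kernel of
$$
\Lambda/(p^i,\omega_n)\to H/(E_n+p^iH).
$$
By Lemma \ref{lemma:cyclic}, both sides have length $ip^n$. So this kernel has the same length as the cokernel $Y_n/p^iY_n$.

By (\ref{eqn:transversal}), $\dim Y_n/pY_n=a_n+O(1)$. By induction on $i$, it is therefore enough to show that $pY_n$ is a quotient of $Y_{n-1}$ by a submodule of bounded length.

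Consider
$$
Z'_n=E_{n-1}/(E_n+\omega_{n-1}\Lambda z),
$$
which is a quotient of $\O[\zeta_{p^n}]$ by Lemma \ref{lemma:cyclic}. Up to $O(1)$, the dimension of $Z'_n/pZ'_n$ is the colength of $\Eb_n+X^{p^{n-1}}\Lb\kappa(z)$ minus that of $\Eb_{n-1}$. Since $\ord_X(e_n\wedge\kappa(z))$ is bounded and $\alpha\leq1/(p+1)$, this is
$$
(a_n+p^{n-1})-p^{n-1}+O(1)=a_n+O(1).
$$
For $n$ greater than some $n_0$, this dimension is less than $p^n-p^{n-1}$. So $Z'_n$ is killed by $p$ and has length $a_n+O(1)$.

In particular $\omega_{n-1}z\notin E_n$ for $n>n_0$. Hence $E_{n-1}\cap\Lambda z\subset(\omega_{n-1}/\omega_{n_0})\Lambda z$. It follows that
$$
Z_n=\ker(Y_n\to Y_{n-1})=E_{n-1}/\bigl(E_n+(E_{n-1}\cap\Lambda z)\bigr)
$$
is the quotient of $Z'_n$ by a submodule killed by $\omega_{n_0}$. That submodule has length at most $p^{n_0}$. So $Z_n$ is a subspace of $Y_n[p]$ of dimension $a_n+O(1)$.

Since $\dim Y_n[p]\leq\dim Y_n/pY_n=a_n+O(1)$, the quotient $Y_n[p]/Z_n$ is bounded. Finally, $pY_n\cong Y_n/Y_n[p]$ and $Y_{n-1}=Y_n/Z_n$.
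\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

It remains to prove the exact formula. Since $\Tb$ has no invariants over any $\Qn$, the group $\Sel(\Qn)[p]$ is a subgroup of $H^1(G_{S,n},\Tb)$, and $\HH^1$ is free. By $(\mu)$, $\HH^1$ has rank one and $\HH^2$ is finite.

In (\ref{eqn:globaldescent}), restriction from $\Qn$ to $\Q_{n+1}$ induces the inclusion of $\HH^2[X^{p^n}]$ in $\HH^2[X^{p^{n+1}}]$. Restriction preserves Selmer groups. So the image of $\Sel(\Qn)[p]$ in $\HH^2$ increases with $n$, and is eventually constant.

Let $z$ generate $U$, and take $\cN_0=\kappa(\Hb)$. The classes in $\HH^1/X^{p^n}$ which satisfy the condition at $p$ form the kernel of $\HH^1/X^{p^n}\to\cN_0/\Eb_n$. Both sides have dimension $p^n$. By (\ref{eqn:transversal}), the kernel has dimension $a_n+\ord_X(e_n\wedge z)$ for $n\gg0$.

These classes are divisible by $X^{p^n-a_n-O(1)}$. The local Iwasawa cohomology of $\Tb$ at a prime other than $p$ is finite, so for $n\gg0$ they are trivial at all other primes above $S$. Thus they lie in the Selmer group, and
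$$
\dim\Sel(\Qn)[p]=a_n+\ord_X(e_n\wedge z)+\text{constant}.
$$
By Corollary \ref{cor:lines} and Proposition \ref{prop:exact}, both $\ord_X(e_n\wedge z)$ and $a_n-q_n$ eventually depend only on the parity of $n$. \qed

\section{Mazur--Tate elements}
\label{sec:MT}

\subsection{Proof of Theorem \ref{thm:C}}

Since $f$ is non-ordinary and $p\nmid N$, the representation $V|_{\Gp}$ is irreducible. By Theorem \ref{thm:B},
$$
D_n:=\dim_\F\Sel(\Qn)[p]\leq\frac{p^n}{p+1}+O(r_n).
$$

The elements $\tilde\theta_n=p^{-\mum}\theta_n(f)$ lie in $\O[G_n]$. By \cite[Proposition 2.5]{PW}, the image of $\tilde\theta_n$ in $\O[G_{n-1}]$ is
$$
a_p\tilde\theta_{n-1}-p^{k-2}\cores^{n-1}_{n-2}(\tilde\theta_{n-2}),
$$
where $a_p$ is the Hecke eigenvalue. This is divisible by $p$, because $k>2$ and $a_p$ is not a unit. So the image of $\tilde\theta_n$ in $\F[G_n]=\F[X]/X^{p^n}$ is divisible by $X^{p^{n-1}}$. If $\mu(\theta_n(f))=\mum$, it follows that $\lambda(\theta_n(f))\geq p^{n-1}$. This proves (1).

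For $m<n$, the reduction of $\cores^n_m(\tilde\theta_m)$ is divisible by $X^{p^n-p^{n-1}}$. So the ideal generated by the Mazur--Tate elements lies in $(p,X^{p^{n-1}})$. The module $\Sel(\Qn)^\vee/p$ is a sum of cyclic $\F[X]$-modules of total dimension $D_n$. Hence the Fitting ideal of $\Sel(\Qn)^\vee$ reduces to $(X^{D_n})$. Since $D_n<p^{n-1}$ for $n\gg0$, this proves (2). \qed

\begin{remark}
\label{rmk:ramified}
If $L$ is ramified, we still have $\alpha\leq\frac12$. The formulas of \cite[Theorems 1 and 2]{PW} give $\lambda(\theta_n(f))\geq p^n-p^{n-1}$. So, under $(\mu)$, equality (\ref{eqn:PW}) fails for every newform to which those formulas apply, whatever its coefficient field.
\end{remark}

\subsection{An example}
\label{sec:example}

Take $p=3$, and let $E=X_0(17)$. This curve is supersingular at $3$, its representation on $E[3]$ is surjective, and $L(E,1)/\Omega_E$ is a $3$-adic unit. By Kurihara's theorem \cite[Theorem 0.1]{Kurihara}, the dual Selmer group of $E$ over $\Qn$ is
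$$
\Z_3[G_n]/\bigl(\theta_n(E),\cores^n_{n-1}\theta_{n-1}(E)\bigr).
$$
Here $\mu(\theta_n(E))=0$ and $\lambda(\theta_n(E))=q_n$, so this group has $3$-rank $q_n$. By Remark \ref{rmk:mu}(\ref{rmk:irr}), $(\mu)$ holds with $j=0$ for every newform whose residual representation is $E[3]$. For all such forms with unramified coefficients, of any weight and level, we obtain unconditionally
$$
\dim_\F\Sel(\Qn)[3]=q_n+\lambda^\pm\qquad(n\gg0).
$$
For arbitrary coefficients and level prime to $3$, the dimension of $\Sel(\Qn)[\varpi]$ is at most $3^n/2+O(1)$.

One such form is a newform of weight $4$ and level $17$ congruent to $E$. By \cite[Theorem 1]{PW}, it has $\mu(\theta_n(f))=0$ and $\lambda(\theta_n(f))=3^n-3^{n-1}+q_{n-1}$ for $n\gg0$. Another is the form of weight $18$, level $17$ and slope $5$ in \cite[\S7]{PW}, for which $\lambda(\theta_n(f))=3^n-3^{n-2}+q_{n-2}$. Equality (\ref{eqn:PW}) fails for both.

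\end{document}
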